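\documentclass[a4paper,12pt]{report}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\nat}{\mathbb{N}_0}
\newcommand{\dm}{\mathbin{\dot{-}}}
\newcommand{\rem}{\mathrm{rm}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\FOM}{\mathrm{FOM}}
\newcommand{\FFOM}{\mathrm{FFOM}}
\newcommand{\XS}{\mathrm{XS}}
\newcommand{\TC}{\mathrm{TC}^0}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\Def}[1]{\par\medskip\textbf{Definition.} #1\par\medskip}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{stat}{Statement}[section]
\newtheorem*{conseq}{Consequence}

\title{FINITE BASES WITHOUT BITWISE CONJUNCTION\\ IN CLASSES OF ELEMENTARY\\ RECURSIVE FUNCTIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\chapter*{Introduction}
\addcontentsline{toc}{chapter}{Introduction}
\renewcommand{\thesection}{\arabic{section}}

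\section{An Overview of Earlier Results}

\subsection{Finite Superposition Bases}

A class of recursive functions is usually described by bounding the resources of a machine, or by a scheme of recursion. A finite basis with respect to superposition needs neither: each function of the class becomes a single formula in a few fixed operations. The search for such bases goes back to A.~Grzegorczyk~\cite{grz}.

For the class $\mathrm K$ of Kalm\'ar elementary functions, the existence of a basis was established by D.~R\"odding~\cite{rod}. S.~S.~Marchenkov found short bases, each of which contained one function defined through the digits of its argument. S.~Mazzanti~\cite{maz02} showed that ordinary arithmetic operations suffice. After a further reduction by Marchenkov~\cite{mar}, M.~Prunescu, L.~Sauras-Altuzarra and J.~M.~Shunia~\cite{pss} arrived at the minimal basis
\[
\{x+y,\quad \rem(x,y),\quad 2^x\}.
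\]

S.~A.~Volkov~\cite{vol} carried this programme over to much smaller classes. He proved that the class $\FFOM$ of functions computable in uniform $\TC$ has the basis
\begin{equation}\label{eq_volkov}
\{x+y,\quad x\dm y,\quad x\wedge y,\quad [x/y],\quad 2^{[\log_2x]^2}\},
\end{equation}
where $x\wedge y$ is the bitwise conjunction. He also described the exponential expansion $\XS$ of the class of Skolem elementary functions, and a hierarchy $\XS^k$ exhausting $\mathrm K$, by formulas of bounded height over
\[
T=\{x+1,\quad xy,\quad x\dm y,\quad x\wedge y,\quad [x/y]\}.
\]
Further bases for $\TC$ and neighbouring classes were obtained by Mazzanti~\cite{maz12,maz15,maz20}.

The non-arithmetic function $x\wedge y$ occurs in all these descriptions from~\cite{vol}, and Volkov points out that the method of~\cite{maz02} does not remove it. The obstacle is the size of intermediate values. The arithmetic formulas in current use count the binary ones of $x$ through the number $\binom{2x}{x}$ (see, for example,~\cite{dp,sp}). The length of that number is exponential in the length of $x$, whereas a formula over (\ref{eq_volkov}) produces only numbers of polynomial length. To our knowledge, no purely arithmetic basis of $\FFOM$ has been found.

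\subsection{Bounded Diophantine Representations}

The same obstacle appears in the bounded version of Hilbert's tenth problem. In 1976 L.~Adleman and K.~Manders~\cite{am} considered the class $\mathrm D$ of sets that have a Diophantine representation with unknowns of polynomially bounded length. They showed that the graph of exponentiation lies in $\mathrm D$ and asked whether $\mathrm D=\NP$. J.~P.~Jones and Yu.~V.~Matiyasevich~\cite{jm} proved that all of $\NP$ is obtained if $x\wedge y$ is allowed in the equations. Partial results and other sufficient conditions are given by C.~Pollett~\cite{pol}. We know of no earlier solution of this problem.

The recent proof of the single-fold conjecture~\cite{oai}, simplified in~\cite{co}, controls the number of solutions in a Diophantine representation. Its main theorem gives no polynomial bound on their length. We use one of its ideas in Chapter~\ref{ch_np}.

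\section{General Description of the Paper}

The paper has two goals:
\begin{itemize}
\item to remove $x\wedge y$ from Volkov's descriptions of $\FFOM$, $\XS$ and $\XS^k$, and to reduce the basis of $\FFOM$ to three functions;
\item to prove that $\mathrm D=\NP$.
\end{itemize}

Both rest on one result of Chapter~\ref{ch_basis}. Given $n$ and finitely many numbers $2^{n^i}$, any function from $\FFOM$ can be computed on $n$-digit arguments by a fixed number of additions, subtractions, multiplications and integer divisions.

As in~\cite{vol}, arrays are handled through their generating functions, but no mask is available to separate the entries. Two devices replace the mask.
\begin{enumerate}
\item An array is stored as the set of nearly constant steps of a Bernstein polynomial. Substituting this polynomial into another one acts on all entries at once. The new entries are recovered by integration, which is itself done in a fixed number of operations.
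\item The residues of an argument modulo all small odd primes are collected simultaneously in the fractional part of one rational number.
\end{enumerate}

Several ingredients are known. Computing powers and values of polynomials from one large number by integer division is due to Bshouty and his coauthors (see~\cite{bmst,lz}). The integration against Bernstein polynomials is that of the Bernstein--Durrmeyer operator~\cite{der}. Statement~\ref{st_residue} uses modulus amplification in the spirit of~\cite{bt}, and the approximation of $1/2$ by $(A+1)/(2A)$ from~\cite{cdl,hab}. The induction over formulas with majority quantifiers follows the plan of~\cite{vol}.

Chapter~\ref{ch_np} derives $\mathrm D=\NP$ in a strong form, where the equation has no long solutions at all. The equality $\mathrm D=\NP$ itself needs only Theorem~\ref{th_term} and the classical use of Pell equations. The absence of long solutions is obtained from heights on an elliptic curve of rank one, an idea taken from~\cite{oai}.

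We do not try to make the formulas short. The results of~\cite{vol} on the class $\mathcal E^2$ and on groups of permutations are not considered.

\section{Summary of the Main Results}

\subsection{Basic definitions}

Let $\nat=\{0,1,2,\ldots\}$ and $x\dm y=\max(x-y,0)$. The quotient and remainder of $x$ by $y$ are $[x/y]$ and $\rem(x,y)$; both are $0$ for $y=0$. We put $[\log_2 0]=0$ and $0^0=1$. The $i$-th binary digit of $x$ is $x\langle i\rangle$, and $\len(x)$ is the number of binary digits. The symbol $\chi(\ldots)$ stands for $1$ if the condition in parentheses holds and for $0$ otherwise. The closure of a set $Q$ under superposition is $[Q]$. Put
\[
\lambda(x)=2^{[\log_2x]^2},\qquad T_0=\{x+1,\quad xy,\quad x\dm y,\quad [x/y]\}.
\]
The class $[T_0]$ contains all constants and $x+y=(x+1)(y+1)\dm(xy+1)$.

A \emph{$\FOM$-formula} is interpreted on a binary word $V$ of length $S$, with variables ranging over $1,\ldots,S$. Its terms are the variables, $1$ and $S$. Its atoms are $t_1\leq t_2$, $t_1\langle t_2-1\rangle=1$, and ``the $t_1$-th symbol of $V$ is $1$''. Formulas are built with logical connectives, $\exists$, $\forall$, and the majority quantifier ``for more than $S/2$ values''. They define exactly the languages of DLOGTIME-uniform $\TC$~\cite{bis}. The class $\FFOM$ consists of the functions $\nat^r\to\nat$ whose values have polynomially bounded length and whose binary digits are computable in uniform $\TC$.

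We use the following known facts.
\begin{enumerate}
\item[(F1)] Uniform $\TC$ functions are closed under composition. They include iterated addition, iterated multiplication, and division with remainder~\cite{hab}. In particular, $\FFOM$ is closed under superposition and contains $T$, $x+y$, $\rem(x,y)$, $\lambda(x)$, $x^{[\log_2y]}$ and $\min(2^x,y)$ (see also~\cite{vol}).
\item[(F2)] Given distinct primes in unary and a residue modulo each, the least number in $\nat$ with these residues is computable, in binary, in uniform $\TC$~\cite{hab}.
\item[(F3)] If a length-preserving word function $F$ is in uniform $\TC$, then some $\FOM$-formula $\varphi(y)$ holds on $V$ exactly when the $y$-th symbol of $F(V)$ is $1$~\cite{bis}.
\end{enumerate}

\subsection{Main results of Chapter \ref{ch_basis}}

\begin{theorem}\label{th_term}
For every $f(x_1,\ldots,x_r)\in\FFOM$ there are a number $c\geq1$ and a function $t\in[T_0]$ such that
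\[
f(\tilde x)=t\bigl(\tilde x,n,2^n,2^{n^2},\ldots,2^{n^c}\bigr)
\]
whenever $n\geq1$ and $x_1,\ldots,x_r<2^n$.
\end{theorem}

In particular, $x\wedge y$ has an arithmetic formula in which all intermediate values have length polynomial in $n$.

\begin{theorem}\label{th_ffom}
The following equalities hold:
\begin{align*}
\FFOM&=\bigl[x+y,\quad x\dm y,\quad [x/y],\quad 2^{[\log_2x]^2}\bigr]\\
&=\bigl[x+y,\quad \rem(x,y),\quad 2^{[\log_2x]^2}\bigr]\\
&=\bigl[x+y,\quad \rem(x,y),\quad x^{[\log_2y]}\bigr].
\end{align*}
No function can be omitted from the second of these bases.
\end{theorem}

We recall the classes of formulas of bounded height from~\cite{vol}. Put $[Q]^0_{2^x}=[Q]^0_{x^y}=[Q]$. Each of $[Q]^{k+1}_{2^x}$ and $[Q]^{k+1}_{x^y}$ is the least class that contains the preceding level, is closed under changes of variables and under substitution of its members into functions from $Q$, and satisfies the corresponding condition:
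\begin{itemize}
\item $2^h\in[Q]^{k+1}_{2^x}$ for all $h\in[Q]^k_{2^x}$;
\item $f^h\in[Q]^{k+1}_{x^y}$ for all $f\in[Q]^{k+1}_{x^y}$ and $h\in[Q]^k_{x^y}$.
\end{itemize}
Let $\mathrm P^0$ be the set of polynomials over $\nat$, and let $\mathrm P^{k+1}=\{2^h:h\in\mathrm P^k\}$. The class $\mathrm S$ of Skolem elementary functions is generated from $0$, $x+1$, $x\dm y$ by superposition and bounded summation. A function $f$ lies in $\XS^k$ if it is bounded by a function from $\mathrm P^{k+1}$ and $f(\tilde x)\langle y\rangle=g(\tilde x,y,m(\tilde x))$ for some $g\in\mathrm S$ and $m\in\mathrm P^k$. The class $\XS$ is $\XS^0$.

\begin{theorem}\label{th_height}
For every $k\geq0$,
\[
\XS^k=[T_0]^{k+1}_{2^x}=[T_0]^{k+1}_{x^y}.
\]
\end{theorem}

\subsection{Main results of Chapter \ref{ch_np}}

A set $A\subseteq\nat$ belongs to $\mathrm D$ if there are polynomials $P$ and $q$ with integer coefficients such that
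\[
x\in A\iff(\exists y_1,\ldots,y_m\leq2^{q(\len(x))})\ P(x,\tilde y)=0.
\]

\begin{theorem}\label{th_np}
A set $A\subseteq\nat$ belongs to $\NP$ if and only if there are polynomials $P$ and $q$ with integer coefficients such that, for every $x\in\nat$:
\begin{enumerate}
\item $x\in A$ exactly when $P(x,\tilde y)=0$ has a solution $\tilde y\in\nat^m$;
\item every such solution satisfies $y_1,\ldots,y_m\leq2^{q(\len(x))}$.
\end{enumerate}
\end{theorem}

\begin{conseq}
$\mathrm D=\NP$.
\end{conseq}

\chapter{Generating Classes by Superposition of Arithmetic Functions Alone}\label{ch_basis}
\renewcommand{\thesection}{\thechapter.\arabic{section}}

\section{Elimination of the Bitwise Conjunction}

\subsection{Definitions}

Fix $r\geq1$. A \emph{point} is a tuple $(n,x_1,\ldots,x_r)$ with $n\geq1$ and $0\leq x_i<2^n$. The numbers, polynomials and arrays of this section depend on the point, and every condition on them must hold at all points. Numbers of variables and of indices do not depend on the point.

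A \emph{size} is a nonzero polynomial in $n$ with coefficients in $\nat$. Any finitely many sizes are dominated by a single one.

\Def{A \emph{scalar} is a rational-valued function of the point obtained from integer constants, $n$, the $x_i$, and the functions $2^L$ ($L$ a size) by finitely many additions, subtractions, multiplications, divisions by nowhere vanishing functions, and applications of $\lfloor\cdot\rfloor$.}

\Def{A polynomial $F\in\mathbb Q[X_1,\ldots,X_d]$ is \emph{moderate} if its degree is at most a size, its coefficients are at most $2^L$ in absolute value for some size $L$, and $WF$ has integer coefficients for some positive integer scalar $W$. Such a $W$ is called a \emph{denominator} of $F$. A moderate polynomial is \emph{accessible} if $F(s_1,\ldots,s_d)$ is a scalar for all scalars $s_1,\ldots,s_d$.}

An \emph{array} is a family of rational numbers $a(i_1,\ldots,i_d)$, where $0\leq i_\nu<N_\nu$ and the $N_\nu$ are sizes. It is extended by zero when a larger range is needed. An array is called moderate, or accessible, if its generating polynomial
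\[
\sum a(i_1,\ldots,i_d)X_1^{i_1}\cdots X_d^{i_d}
\]
is so. An array is \emph{small} if its entries are integers bounded in absolute value by a size. A predicate on indices is accessible if its characteristic array is accessible.

We write $[X^k]F$ for the coefficient of $X^k$ in $F$, and put
\[
\Gamma_N(X)=\sum_{i<N}X^i,\qquad c_l=4^{-l}\binom{2l}{l}.
\]
The \emph{diagonal} of $\sum H_{ij}(\tilde Z)X^iY^j$ with respect to $X,Y$ is $\sum H_{ii}(\tilde Z)X^i$.

\subsection{Operations on Accessible Polynomials}

\begin{stat}\label{st_scalar}
Every scalar is a moderate polynomial of degree $0$. Every scalar with values in $\nat$ has the form
\begin{equation}\label{eq_form}
t\bigl(\tilde x,n,2^n,\ldots,2^{n^c}\bigr),\qquad t\in[T_0].
\end{equation}
\end{stat}
\begin{proof}
We show by induction that every scalar equals $(u-v)/w$, where $u,v,w$ are $\nat$-valued scalars of the form (\ref{eq_form}) and $w>0$. This is clear for the initial scalars, since $2^L$ is a product of a constant and of fixed powers of the numbers $2^{n^i}$. It is preserved by sums, differences and products. For the remaining two operations use
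\[
\frac{w}{u-v}=\frac{wu-wv}{(u^2+v^2)\dm2uv},\qquad
\Bigl\lfloor\frac{u-v}{w}\Bigr\rfloor=\Bigl[\frac{u+v(w\dm1)}{w}\Bigr]-v.
\]
Thus $w$ is a denominator, and every function (\ref{eq_form}) is bounded by some $2^L$. A scalar with values in $\nat$ equals $[(u\dm v)/w]$.
\end{proof}

The following observation will be used three times. Let $a$ and $m>0$ be integer scalars, and let $z$ be an integer function of the point. Then
\begin{equation}\label{eq_centre}
z\equiv a\pmod m\ \text{ and }\ 2|z|<m\quad\Longrightarrow\quad z=a-m\lfloor a/m+1/2\rfloor,
\end{equation}
so in this case $z$ is a scalar.

\begin{stat}\label{st_eval}
\textup{(a)} If $s$ is a scalar and $N$ is a size, then $s^N$ is a scalar.

\textup{(b)} Let $f(X)$ be moderate, and let $f(2^L)$ be a scalar for every size $L$. Then $f$ is accessible, and $[X^K]f$ is a scalar for every size $K$.
\end{stat}
\begin{proof}
(a) For an integer scalar $s$, choose a size $L$ with $2^L-s>2|s|^N$. Since $s^N\equiv2^{LN}\pmod{2^L-s}$, (\ref{eq_centre}) applies. In general, write $s$ as a quotient of integer scalars.

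(b) After multiplying by a denominator, we may assume that the coefficients $f_k$ are integers. Let $D$ be a size bounding the degree. Let $s=u/w$, where $u$ and $w>0$ are integer scalars, and let $B=2^L$. The integer $w^Df(s)=\sum f_ku^kw^{D-k}$ satisfies
\[
w^Df(s)\equiv w^Df(B)\pmod{wB-u}.
\]
For a large size $L$, the modulus exceeds $2|w^Df(s)|$. By (a) and (\ref{eq_centre}), $f(s)$ is a scalar.

Next take $B>2\max|f_k|+1$. Then $\sum_{k<K}|f_k|B^{k-K}<1/2$, and therefore
\[
\lfloor f(B)/B^K+1/2\rfloor=\sum_{k\geq K}f_kB^{k-K}\equiv f_K\pmod B.
\]
Apply (\ref{eq_centre}) once more.
\end{proof}

\begin{stat}\label{st_poly}
Scalars and the polynomials $X$, $X^N$, $\Gamma_N(X)$, where $N$ is a size, are accessible. Accessible polynomials are closed under sums, products, substitution into one another, and diagonals.
\end{stat}
\begin{proof}
The first assertion follows from Statements~\ref{st_scalar} and~\ref{st_eval}, because $\Gamma_N(2^L)=(2^{LN}-1)/(2^L-1)$.

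All four operations preserve moderateness. We check this for a substitution $F(G_1,\ldots,G_d)$, the other cases being simpler. Let $\|\cdot\|$ be the sum of the absolute values of the coefficients. It is submultiplicative, and it is bounded by some $2^L$ on each moderate polynomial. If a size $D$ bounds $\deg F$, then the result has degree at most $D\max\deg G_i$ and norm at most $\|F\|\max(1,\|G_1\|,\ldots,\|G_d\|)^D$. It has the denominator $W_F(W_{G_1}\cdots W_{G_d})^D$, which is a scalar by Statement~\ref{st_eval}(a).

Sums, products and substitutions evidently take scalar values at scalars. For the diagonal, let $H(X,Y,\tilde Z)$ be accessible, let a size $D$ bound its degree, and let $s,\tilde s$ be scalars. The polynomial
\[
f(U)=U^DH(sU,1/U,\tilde s)
\]
is moderate, and each $f(2^L)$ is a scalar. The value of the diagonal at $(s,\tilde s)$ is $[U^D]f$, which is a scalar by Statement~\ref{st_eval}(b).
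\end{proof}

\begin{stat}\label{st_array}
Accessible arrays are closed under the following operations:
\begin{enumerate}
\item entrywise sums and products, and multiplication by scalars;
\item introduction of a dummy index, restriction of a range, and summation over an index;
\item merging two indices $i<N$, $j<N'$ into the single index $iN'+j$, and the inverse operation.
\end{enumerate}
Over any ranges, the array $c_l$ and every fixed polynomial in the indices with scalar coefficients are accessible.
\end{stat}
\begin{proof}
Sums and scalar multiples are clear. For an entrywise product, multiply the generating polynomials in disjoint variables and take one diagonal for each index. A dummy index corresponds to multiplication by $\Gamma_N$ in a new variable. Restriction is the entrywise product with an array of ones. Summation is substitution of $1$ for a variable.

Merging replaces $F(X,Y)$ by $F(Z^{N'},Z)$. For the inverse operation, multiply by $\chi(l=iN'+j)$ and sum over $l$. This last array has generating polynomial $\Gamma_N(XZ^{N'})\Gamma_{N'}(YZ)$.

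The array $c_l$, $l<N$, is generated by the diagonal of $\Gamma_N(X(1+Y)^2/4)$. The array $\chi(i=j+k+1)$, $j,k<N$, is generated by $X\Gamma_N(XY)\Gamma_N(XZ)$. Restricting it to $i<N$ and summing over $j,k$ gives the array $i$. Polynomials in the indices now follow from the first two items.
\end{proof}

\begin{stat}\label{st_limit}
Let $a$ be a moderate array. Suppose that for every size $L$ there is an accessible array $b$ with the same ranges whose entries differ from those of $a$ by at most $2^{-L}$. Then $a$ is accessible.
\end{stat}
\begin{proof}
Let $F$ and $G$ generate $a$ and $b$, and fix scalars $\tilde s$. By moderateness and Statement~\ref{st_eval}(a), there is a positive integer scalar $W$, independent of $L$, for which $WF(\tilde s)$ is an integer. We have
\[
W|F(\tilde s)-G(\tilde s)|\leq2^{-L}\,W\prod_\nu\Gamma_{N_\nu}(|s_\nu|).
\]
For a large size $L$, this is less than $1/2$. Then $F(\tilde s)=\lfloor WG(\tilde s)+1/2\rfloor/W$ is a scalar.
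\end{proof}

\subsection{Entrywise Application of a Polynomial}

Statement~\ref{st_array} only lets us apply a polynomial of fixed degree to the entries of an array. The next statement removes this restriction. It is the main step of the paper.

\begin{stat}\label{st_key}
If $a$ is an accessible array and $\Phi(Y)$ is an accessible polynomial, then the array $\Phi(a(i_1,\ldots,i_d))$ is accessible.
\end{stat}
\begin{proof}
After merging indices, we may assume that the array is $a(j)$, $j<N$, with generating polynomial $F$. The array $\Phi(a(j))$ is moderate, so by Statement~\ref{st_limit} it suffices to approximate it.

Choose $A\leq\Lambda$, each of the form $2^L$ with $L$ a size, such that $|a(j)|\leq A$ for all $j$, and $|\Phi|,|\Phi'|\leq\Lambda$ on $[-A,A]$. Let $K$ be a size, to be chosen at the end. Put
\[
D=8NK,\qquad M=ND,\qquad \varepsilon=e^{-K},\qquad
\beta_m(t)=\binom Mm t^m(1-t)^{M-m}.
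\]
For $t\in[0,1]$, the numbers $\beta_0(t),\ldots,\beta_M(t)$ form a binomial distribution. Hoeffding's inequality~\cite{hoe} gives
\begin{equation}\label{eq_hoeff}
\sum_{|m/M-t|\geq1/(4N)}\beta_m(t)\leq2\exp\Bigl(-\frac{M}{8N^2}\Bigr)=2\varepsilon.
\end{equation}
For $j<N$, put $m_j=jD+D/2$. Let $I_j$ be the closed interval with centre $m_j/M=(j+\frac12)/N$ and radius $1/(4N)$.

\emph{Step 1: storing the array.} Define
\[
P(t)=\sum_{j<N}a(j)\sum_{jD\leq m<(j+1)D}\beta_m(t).
\]
This polynomial is accessible. To obtain it, take the diagonal with respect to $Z,Z'$ of
\[
(1-t+tZ)^M\cdot F(Z'^D)\,\Gamma_D(Z')
\]
and put $Z=1$.

Clearly $|P|\leq A$ on $[0,1]$. If $t\in I_j$ and $|m/M-t|<1/(4N)$, then $jD<m<(j+1)D$. Hence (\ref{eq_hoeff}) gives
\begin{equation}\label{eq_step}
|P(t)-a(j)|\leq4A\varepsilon\qquad(t\in I_j).
\end{equation}

\emph{Step 2: integration.} The polynomial $C(t)=\sum_{l<M}c_l(2t-1)^{2l}$ is accessible. For a polynomial $g(t)$, put
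\[
J(g)=\sum_kc_k\,[t^k]\bigl(2t(1-t)C(t)g(t)\bigr).
\]
The numbers $c_k$ are the moments of the arcsine distribution:
\[
c_k=\frac1\pi\int_0^1\frac{t^k\,dt}{\sqrt{t(1-t)}}.
\]
Therefore
\begin{equation}\label{eq_int}
\pi J(g)=\int_0^1g(t)\omega(t)\,dt,\qquad\text{where }\omega(t)=2\sqrt{t(1-t)}\,C(t).
\end{equation}

Let $0<t<1$ and $z=(2t-1)^2$. Then $\sum_{l\geq0}c_lz^l=(1-z)^{-1/2}$ and $\omega=(1-z)^{1/2}\sum_{l<M}c_lz^l$. The sequence $c_l$ decreases, so $\sum_{l\geq M}c_lz^l\leq z^M\sum_{l\geq0}c_lz^l$. It follows that $1-z^M\leq\omega\leq1$. On $I_j$ we have $|2t-1|\leq1-1/(2N)$, and so $z^M\leq e^{-M/N}\leq\varepsilon$. Thus
\begin{equation}\label{eq_omega}
0\leq\omega\leq1\text{ on }[0,1],\qquad 1-\omega\leq\varepsilon\text{ on each }I_j.
\end{equation}

\emph{Step 3: recovering the entries.} Put
\[
b(j)=J\bigl(\beta_{m_j}\cdot\Phi(P)\bigr),\qquad b_*=J(\beta_{m_0}).
\]
To see that $b$ is accessible, regard the accessible polynomial
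\[
2t(1-t)\,C(t)\,\Phi(P(t))\,(1-t+tZ)^M
\]
as an array with indices $k$ (for $t$) and $m$ (for $Z$). Multiply it by $c_k$ and by $\chi(m=m_j)$, and sum over $k$ and $m$. Here $\chi(m=m_j)$ is accessible, since it is generated by $Z^{D/2}\Gamma_N(XZ^D)$.

The same construction with $\Phi=1$, followed by $X=0$, shows that $b_*$ is a scalar. It is positive by (\ref{eq_int}). Hence the array $b(j)/b_*$ is accessible.

The function $(M+1)\beta_{m_j}$ is a probability density on $[0,1]$. By (\ref{eq_hoeff}), it is at most $2(M+1)\varepsilon$ outside $I_j$. The quantity $|\Phi(P(t))\omega(t)-\Phi(a(j))|$ is at most $2\Lambda$ on $[0,1]$. By (\ref{eq_step}) and (\ref{eq_omega}), it is at most $4A\Lambda\varepsilon+\Lambda\varepsilon$ on $I_j$. Integrating against the density, we obtain
\[
|\pi(M+1)b(j)-\Phi(a(j))|\leq5\Lambda^2\varepsilon+4\Lambda(M+1)\varepsilon\leq\delta,
\]
where $\delta=9\Lambda^2(M+1)\varepsilon$. In the same way, $|\pi(M+1)b_*-1|\leq\delta$. If $\delta\leq1/2$, it follows that
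\[
\Bigl|\frac{b(j)}{b_*}-\Phi(a(j))\Bigr|\leq4\Lambda\delta=36\Lambda^3(8N^2K+1)e^{-K}.
\]
Neither $\Lambda$ nor $N$ depends on $K$. So, for any given size $L$, a sufficiently large size $K$ makes the right-hand side at most $2^{-L}$, and in particular makes $\delta\leq1/2$.
\end{proof}

\begin{stat}\label{st_tools}
Let $a$ and $b$ be accessible arrays with the same ranges, where $b$ is small. Let $N$ be a size. The following arrays are accessible:
\begin{enumerate}
\item $\chi(b=0)$ and $\chi(b\geq0)$;
\item the entrywise power $a^b$, provided $b\geq0$;
\item $1/\max(p,1)$, where $p<N$.
\end{enumerate}
\end{stat}
\begin{proof}
1. Let a size $H$ bound $|b|$. For any size $K$, the array $(1-b^2/H^2)^K$ is accessible by Statement~\ref{st_key}. It differs from $\chi(b=0)$ by at most $e^{-K/H^2}$, so Statement~\ref{st_limit} applies. Further, $\chi(b\geq0)=\sum_{k\leq H}\chi(b-k=0)$.

2. Let $H$ be a size with $b<H$. The array $a(\tilde\imath)^k$, with a new index $k<H$, is moderate. At scalars $\tilde s,s$, its generating polynomial takes the value
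\[
\sum_{\tilde\imath}\Gamma_H\bigl(s\,a(\tilde\imath)\bigr)s_1^{i_1}\cdots s_d^{i_d}.
\]
This is a scalar by Statement~\ref{st_key} with $\Phi(Y)=\Gamma_H(sY)$. So this array is accessible, and $a^b=\sum_{k<H}a^k\chi(b-k=0)$.

3. In the identity
\[
N!=\sum_{j\leq N}(-1)^{N-j}\binom Nj\,j^N,
\]
the array $(-1)^{N-j}\binom Nj$ is generated by $(X-1)^N$, and the array $j^N$ is accessible by Statement~\ref{st_key}. Hence $N!$ is a scalar.

Put $\bar p=\max(p,1)=p+\chi(p=0)$. The array $1/\bar p$ has denominator $N!$, so it is moderate. It differs by at most $e^{-K/N}$ from the accessible array
\[
\frac1N\Gamma_K\Bigl(1-\frac{\bar p}N\Bigr)=\frac{1-(1-\bar p/N)^K}{\bar p}.
\]
Statement~\ref{st_limit} completes the proof.
\end{proof}

\subsection{Accessibility of Predicates Defined by FOM-formulas}

\begin{stat}\label{st_logic}
Equalities and inequalities between small accessible arrays are accessible predicates. Accessible predicates are closed under logical connectives and under the quantifiers $\exists$, $\forall$ and majority applied to an index.
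\end{stat}
\begin{proof}
The first assertion is item 1 of Statement~\ref{st_tools}. Negation and conjunction correspond to $1-\chi$ and to the entrywise product. The sum of a characteristic array over an index is small and accessible. Each of the three quantifiers compares this sum, or twice this sum, with $0$ or with a size.
\end{proof}

In particular, divisibility, congruence and primality of indices are accessible predicates.

\begin{stat}\label{st_fom}
Let $V$ be a binary word depending on the point, whose length $S$ is a size. Suppose that the array of its symbols is accessible. Then for every $\FOM$-formula $\varphi(y_1,\ldots,y_d)$, the predicate ``$\varphi(i_1+1,\ldots,i_d+1)$ holds on $V$'', where $i_\nu<S$, is accessible.
\end{stat}
\begin{proof}
By Statement~\ref{st_logic} and induction on $\varphi$, it suffices to treat the atoms. Comparisons have already been treated. The $t$-th symbol of $V$ is $\sum_{i<S}V_{i+1}\chi(t=i+1)$, where $V_{i+1}$ denotes the $(i+1)$-th symbol.

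A number $k\geq1$ is a power of two if and only if all its divisors greater than $1$ are even. The equality $k=2^l$ holds if and only if $k$ is a power of two and exactly $l$ smaller numbers are powers of two. So this equality is accessible. Finally, $t_1\langle t_2-1\rangle=1$ holds if and only if there are $k,u,v\leq S$ with
\[
k=2^{t_2-1},\qquad v<k,\qquad t_1=2ku+k+v.\qedhere
\]
\end{proof}

\subsection{The Table of Residues of an Argument}

So far the arguments $x_i$ have entered arrays only as whole numbers. The next statement gives access to their residues.

\begin{stat}\label{st_residue}
Let $x$ be one of $x_1,\ldots,x_r$, and let $N$ be a size. The array
\[
R_x(p,q)=\chi\bigl(p\text{ is an odd prime},\ q<p,\ x\equiv q\ (\mathrm{mod}\ p)\bigr),\qquad p,q<N,
\]
is accessible.
\end{stat}
\begin{proof}
Put $f(X)=\sum R_x(p,q)X^{pN+q}$. This polynomial is moderate. By Statements~\ref{st_eval}(b) and~\ref{st_array}, it suffices to show that $f(2^L)$ is a scalar for every size $L$. Put
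\[
E=LN^2,\qquad k=E+N,\qquad K=kE,\qquad e(p,q)=L(N^2-pN-q).
\]
Then $1\leq e(p,q)\leq E$. For odd primes $p<N$ and for $q<p$, let
\[
I(p,q)=\bigl(1-(x-q)^{(p-1)K}\bigr)^K,\qquad
h(p,q)=\Bigl(\frac{1+p^{-k}}2\Bigr)^{e(p,q)}.
\]
Let $\sigma$ be the sum of $I(p,q)h(p,q)$ over all such pairs.

The number $\sigma$ is a scalar. Indeed, replace $p$ by $\max(p,1)$ in the formulas for $I$ and $h$. They then define accessible arrays for all $p,q<N$, by Statements~\ref{st_key} and~\ref{st_tools}. The range of summation is an accessible predicate by Statement~\ref{st_logic}.

If $p$ divides $x-q$, then $p^K$ divides $(x-q)^{(p-1)K}$. Otherwise $p$ divides $1-(x-q)^{(p-1)K}$, by Fermat's theorem. In both cases
\[
I(p,q)\equiv R_x(p,q)\pmod{p^K}.
\]
Since $p$ is odd, $(1+p^{-k})/2$ is an integer divided by $p^k$. Since $k\,e(p,q)\leq K$, the number $p^Kh(p,q)$ is an integer. Hence $\sigma$ differs by an integer from
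\[
\sigma'=\sum R_x(p,q)h(p,q).
\]

For $0\leq z\leq1$ and an integer $e\geq1$, we have $(1+z)^e-1\leq(2^e-1)z$. Therefore
\[
0\leq h(p,q)-2^{-e(p,q)}<3^{-k}.
\]
Fewer than $N$ entries of $R_x$ are nonzero, and $N3^{-k}<2^{-E}$. Also $\sum R_x(p,q)2^{-e(p,q)}=2^{-E}f(2^L)$. It follows that
\[
\sigma'=2^{-E}\bigl(f(2^L)+\theta\bigr),\qquad0\leq\theta<1.
\]
As $0\leq f(2^L)\leq2^E-1$, the number $\sigma'$ lies in $[0,1)$. So it is the fractional part of $\sigma$, and
\[
f(2^L)=\bigl\lfloor2^E(\sigma-\lfloor\sigma\rfloor)\bigr\rfloor.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th_term}}

Let $f(x_1,\ldots,x_r)\in\FFOM$. Choose a size $N$ such that $\len(f(\tilde x))\leq N$ and there are at least $n$ odd primes below $N$. The latter is possible by Chebyshev's estimate. The product of these primes exceeds $2^n$, so $x_i$ is the least number with the residues recorded in $R_{x_i}$.

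Write the tables $R_{x_1},\ldots,R_{x_r}$ row by row, one after another. This gives a word $V$ of length $S=rN^2$. The array of its symbols is accessible by Statements~\ref{st_residue} and~\ref{st_array}.

By (F1) and (F2), a uniform $\TC$ function recovers $x_1,\ldots,x_r$ from $V$, applies $f$, and outputs the $S$ lowest digits of the result. By (F3), there is a $\FOM$-formula $\varphi(y)$ that holds on $V$ exactly when $f(\tilde x)\langle y-1\rangle=1$.

By Statement~\ref{st_fom}, the array $f(\tilde x)\langle i\rangle$, $i<S$, is accessible. Its generating polynomial takes the value $f(\tilde x)$ at $2$. Thus $f(\tilde x)$ is a scalar, and Statement~\ref{st_scalar} gives the required formula. \qed

\section{Arithmetic Bases of FFOM}

\subsection{Some Functions Generated by the Three Systems}

The formula for $xy$ in the first part of the next proof is adapted from~\cite{vol}. The formulas for $x\dm y$ and $[x/y]$ are Marchenkov's~\cite{mar}, up to the choice of an auxiliary term. The formula for $x^2$ adapts the one in~\cite{pss}.

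\begin{stat}\label{st_systems}
The closure of each of the three systems in Theorem~\ref{th_ffom} contains $T_0$ and $\lambda$.
\end{stat}
\begin{proof}
For $z\geq8$ and $l=[\log_2z]$ we have
\begin{equation}\label{eq_lambda}
z^2<2^{2l+2}\leq2^{l^2}=\lambda(z).
\end{equation}

\emph{The first system.} The constants come from $0=x\dm x$ and $1=\lambda(0)$, so only $xy$ is missing. Put $A=\lambda(\lambda(x+y+8))$ and $q=[[A/x]/y]$. By (\ref{eq_lambda}), $A>16x^2y^2$. If $xy>0$, then $q=[A/(xy)]\geq xy$ and $0\leq A-qxy<xy$. Hence $xy=[A/q]$. This also holds for $xy=0$, when $q=0$.

\emph{The second system.} Here $0=\rem(x,x)$ and $1=\lambda(0)$. With $z=x+y+1$, a check of the cases $x\geq y$ and $x<y$ gives
\[
x\dm y=\rem\bigl(\rem(z+x,z+y),\,z+x\bigr).
\]
Let $B=\lambda(x+8)=2^m$. Then $m\geq9$ and $B>x^2$. Since $\lambda(B)=2^{m^2}$ and $\lambda(2B)=2^{m^2+2m+1}$, we have
\[
2B^2=\rem\bigl(\lambda(2B),\,\lambda(B)\dm1\bigr),\qquad x^2=\rem(4B^2,\,2B+x).
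\]
This yields $2xy=(x+y)^2\dm(x^2+y^2)$. Next,
\[
[x/y]=\rem\bigl(2(x+1)(x\dm\rem(x,y)),\ 2(x+1)y\dm1\bigr).
\]
Indeed, for $y>0$ the first argument is $2(x+1)y\,[x/y]$, and $[x/y]$ is less than the modulus. For $y=0$ both sides vanish. Finally, $xy=[2xy/2]$.

\emph{The third system.} It generates $0$, then $1=x^{[\log_20]}$, and then $\lambda(x)=(2^{[\log_2x]})^{[\log_2x]}$. So its closure contains the second system.
\end{proof}

\begin{stat}\label{st_incl}
$\FFOM\subseteq[T_0\cup\{\lambda\}]$.
\end{stat}
\begin{proof}
Let $f(\tilde x)\in\FFOM$. Put $B=\lambda(x_1+\ldots+x_r+8)=2^m$ and $n=2m$. Then $x_i<2^n$. By Theorem~\ref{th_term}, it suffices to express $n$ and each $2^{n^i}$ as functions of $\tilde x$ in $[T_0\cup\{\lambda\}]$.

Since $\lambda(B)=B^m$ and $m<B-1$, the number $m$ is the remainder of
\[
\frac{\lambda(B)-1}{B-1}=1+B+\ldots+B^{m-1}
\]
modulo $B-1$. This gives $n$. For every $a\in\nat$,
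\[
2^{an}=\frac{\lambda(2^aB)}{\lambda(2^a)\lambda(B)}.
\]
Taking $a=1,n,n^2,\ldots$ in turn gives $2^n,2^{n^2},2^{n^3},\ldots$
\end{proof}

\subsection{Proof of Theorem \ref{th_ffom}}

By (F1), the three closures are contained in $\FFOM$. The reverse inclusions follow from Statements~\ref{st_systems} and~\ref{st_incl}.

It remains to show that the basis $\{x+y,\ \rem(x,y),\ \lambda(x)\}$ is minimal. Functions generated by $x+y$ and $\rem$ have at most linear growth, unlike $\lambda$. Functions generated by $x+y$ and $\lambda$ are nondecreasing, unlike $\rem$. Functions generated by $\rem$ and $\lambda$ preserve the set $\{0,1\}$, unlike $x+y$. \qed

\section{Formulas of an Arbitrary Height}

\subsection{Proof of Theorem \ref{th_height}}

Theorem 3 of~\cite{vol} gives $\XS^k=[T]^{k+1}_{2^x}=[T]^{k+1}_{x^y}$. Since $2\in[T_0]$ and $T_0\subseteq T$, we have
\[
[T_0]^{k+1}_{2^x}\subseteq[T_0]^{k+1}_{x^y}\subseteq[T]^{k+1}_{x^y}=\XS^k.
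\]
So it suffices to prove that $[T]^{k+1}_{2^x}\subseteq[T_0]^{k+1}_{2^x}$.

Let $f(\tilde x)$ be given by a formula over $T$ and $2^x$ with exponentials nested at most $k+1$ deep. The functions of $T$ are bounded by polynomials. Hence there is $h\in\mathrm P^k$ such that $2^{h(\tilde x)}$ bounds the values of all subformulas.

As in~\cite{vol}, replace every subformula $2^F$ by $\min(2^F,z)$, where $z$ is a new variable. By (F1), the new formula defines a function $g(\tilde x,z)\in\FFOM$, and $f(\tilde x)=g(\tilde x,2^{h(\tilde x)})$.

Put $n=h(\tilde x)+x_1+\ldots+x_r+1$. Theorem~\ref{th_term}, applied to $g$, gives $t\in[T_0]$ with
\[
f(\tilde x)=t\bigl(\tilde x,2^{h(\tilde x)},n,2^n,\ldots,2^{n^c}\bigr).
\]
The functions $h,n,n^2,\ldots,n^c$ belong to $[T_0]^k_{2^x}$. Therefore $f\in[T_0]^{k+1}_{2^x}$. \qed

\chapter{Diophantine Representations of the Class NP}\label{ch_np}

\section{Definitions}

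A \emph{system} is a finite conjunction of polynomial equations with integer coefficients and with unknowns in $\nat$. By summing squares, it is equivalent to one equation in the same unknowns.

Inequalities, congruences and the graphs of the functions from $T_0$ can be written as systems. The additional unknowns can be chosen bounded by a fixed polynomial in the quantities involved. For an inequality, the additional unknown is determined by these quantities. For example, $z=x\dm y$ becomes $z+y=x+s$, $zs=0$, and $z=[x/y]$ becomes
\[
(y+z)\bigl((x-zy-s)^2+(y-s-s'-1)^2\bigr)=0.
\]
Logarithms in this chapter are to base $2$.

\section{A System with Solutions of Quadratic Length}

A single-fold Diophantine function $g$ with $\log g(u)$ of order $(\log u)^2$ is constructed from elliptic heights in~\cite{oai} and~\cite{co}. The next statement is a variant of that construction. We prove it because we need a bound on all the unknowns.

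\begin{stat}\label{st_growth}
There are a system $G$, with a parameter $u$ and with unknowns including $v$, and positive constants $u_0,\gamma_1,\gamma_2$, such that for all $u\geq u_0$:
\begin{enumerate}
\item in every solution, $v\geq u$ and all unknowns are at most $2^{\gamma_2(\log u)^2}$;
\item some solution has $v\geq2^{\gamma_1(\log u)^2}$.
\end{enumerate}
\end{stat}
\begin{proof}
The group of rational points of the elliptic curve $\eta^2+\eta=\xi^3-\xi$ is infinite cyclic, with generator $P=(0,0)$~\cite[curve 37A1]{cre}. For an affine point $Q$ with $\xi(Q)=a/b$ in lowest terms, put $H(Q)=a^2+b^2$. The properties of the canonical height~\cite[Theorem VIII.9.3]{sil} give a constant $\gamma>0$ such that
\begin{equation}\label{eq_height}
\log H(kP)=\gamma k^2+O(1)\qquad(k\neq0).
\end{equation}
The points with $\xi=0$ are $\pm P$. For any other affine point $Q=(\xi,\eta)$, the addition law gives
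\[
\xi(Q+P)=-\frac{\xi+\eta}{\xi^2},\qquad\xi(Q-P)=\frac{\eta+1-\xi}{\xi^2}.
\]

The system $G$ uses integers $a,b,c,e,f,a_\pm,b_\pm$. Each is written as a difference of two unknowns that are required to be at most $2v$. The conditions are
\begin{gather*}
a^2,\ b,\ b_+,\ b_-\geq1,\qquad ae+bf=1,\qquad c^2+b^2c=a^3b-ab^3,\\
a^2a_+=-(ab+c)\,b_+,\qquad a^2a_-=(c+b^2-ab)\,b_-,\\
a_\pm^2+b_\pm^2\leq u(a^2+b^2),\qquad v=u+a^2+b^2.
\end{gather*}

In any solution, $Q=(a/b,c/b^2)$ is a point $kP$ with $|k|\geq2$. Moreover, $H(Q)=a^2+b^2$ and $\xi(Q\pm P)=a_\pm/b_\pm$. Hence $H(Q\pm P)\leq uH(Q)$ for both signs. By (\ref{eq_height}),
\[
\gamma(2|k|+1)\leq\log u+O(1),
\]
and so $\log v=O((\log u)^2)$. All unknowns are bounded by a fixed polynomial in $v$. This proves item 1.

For item 2, take $k=\lfloor(\log u)/(4\gamma)\rfloor$ and $Q=kP$. Write $\xi(Q)=a/b$ and $\xi(Q\pm P)=a_\pm/b_\pm$ in lowest terms. For large $u$, (\ref{eq_height}) gives $H(Q\pm P)\leq uH(Q)$ and $\log H(Q)\geq\gamma_1(\log u)^2$.

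The rational number $c=b^2\eta(Q)$ is a root of a monic integer polynomial, so it is an integer. Since $|c(c+b^2)|\leq v^2$ and $b^2\leq v$, we have $|c|\leq2v$. The numbers $a,b,a_\pm,b_\pm$ and suitable B\'ezout coefficients $e,f$ are at most $v$ in absolute value. Thus all the conditions hold.
\end{proof}

Fix $j\geq1$ and join $j$ copies of $G$, using the unknown $v$ of each copy as the parameter of the next. Call the first parameter $X$ and the last unknown $v$ by the name $U$. Induction on $j$ gives the following.

\begin{conseq}
For every $j\geq1$ there are a system $G_j$ and positive constants $\kappa_1,\kappa_2$ with these properties for all $X\geq u_0$. In every solution, all unknowns are at most $2^{\kappa_2(\log X)^{2^j}}$. Some solution has $U\geq2^{\kappa_1(\log X)^{2^j}}$.
\end{conseq}

\section{Powers of Two}

The next statement is a form of the result of~\cite{am} on exponentiation. We include the proof to make the bounds explicit.

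\begin{stat}\label{st_pell}
There are a system $E(X,e,z)$, with further unknowns, and a constant $\gamma_3$ such that for all $X\geq2$:
\begin{enumerate}
\item if all unknowns of a solution are less than $2^X$, then $z=2^e$;
\item if $e<X$, there is a solution with $z=2^e$ in which all unknowns are at most $2^{\gamma_3(e+1)^2\log X}$.
\end{enumerate}
\end{stat}
\begin{proof}
For $b\geq3$, define $\alpha_b(0)=0$, $\alpha_b(1)=1$ and $\alpha_b(k+2)=b\alpha_b(k+1)-\alpha_b(k)$. The solutions of $u^2-buv+v^2=1$ with $u>v\geq0$ are exactly the pairs $(\alpha_b(k+1),\alpha_b(k))$~\cite[Section 2.1]{mat}. Induction on $k$ gives
\begin{gather*}
2^k\leq\alpha_b(k+1)\leq b^k,\qquad\alpha_b(k)\equiv k\pmod{b-2},\\
2^k\equiv\alpha_b(k+1)-(b-2)\alpha_b(k)\pmod{2b-5}.
\end{gather*}
Let $E$ consist of the conditions
\begin{gather*}
e<X,\qquad b_1=X+3,\qquad b_2=b_1+u_1,\\
u_i^2-b_iu_iv_i+v_i^2=1,\qquad u_i>v_i,\qquad v_i\equiv e\pmod{b_i-2}\qquad(i=1,2),\\
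z\equiv u_2-(b_2-2)v_2\pmod{2b_2-5},\qquad z<2b_2-5.
\end{gather*}
In a solution, $(u_i,v_i)=(\alpha_{b_i}(k_i+1),\alpha_{b_i}(k_i))$ for some $k_i$. If $u_i<2^X$, then $k_i<X$. Since $k_i\equiv e$ modulo a number greater than $X$, we get $k_i=e$. Now $2^e\leq u_1<2b_2-5$, and the last two conditions give $z=2^e$.

For item 2, take $k_1=k_2=e$. Then $u_1\leq(X+3)^e$ and $u_2\leq b_2^e$, which gives the stated bound.
\end{proof}

\section{Proof of Theorem \ref{th_np}}

A set with a representation as in the theorem lies in $\mathrm D$. Also $\mathrm D\subseteq\NP$, since a solution of polynomial length can be guessed and checked.

Conversely, let $A\in\NP$. The correctness of the table of an accepting computation is a conjunction of local conditions, so it can be checked in uniform $\TC$. Hence there is $g(x,w)\in\FFOM$ with the following two properties. If $g(x,w)=0$ for some $w$, then $x\in A$. If $x\in A$, then $g(x,w)=0$ for some $w$ of length polynomial in $\len(x)$.

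Let $t$ and $c$ be given by Theorem~\ref{th_term} for $g$. Let $\Sigma(x,X)$ be the system
\begin{gather*}
n\geq1,\qquad x<z_1,\qquad w<z_1,\qquad E(X,n^i,z_i)\quad(1\leq i\leq c),\\
t(x,w,n,z_1,\ldots,z_c)=0.
\end{gather*}
The copies of $E$ have separate further unknowns. The last condition is written with one new unknown for each subformula of $t$. This system has two properties.

\begin{enumerate}
\item[(a)] If $X\geq2$ and $\Sigma(x,X)$ has a solution with all unknowns less than $2^X$, then $x\in A$. Indeed, Statement~\ref{st_pell} gives $z_i=2^{n^i}$. Then $x,w<2^n$, and Theorem~\ref{th_term} gives $g(x,w)=0$.

\item[(b)] There are constants $d$ and $X_0$ such that, for $x\in A$ and $X\geq\max(x,X_0)$, the system has a solution with all unknowns at most $2^{(\log X)^d}$. Indeed, choose $w$ and $n\geq1$ with $g(x,w)=0$, with $x,w<2^n$, and with $n$ bounded by a fixed polynomial in $\log X$. For large $X$ we have $n^c<X$, so item 2 of Statement~\ref{st_pell} applies. The values of the subformulas of $t$ have length polynomial in $n$.
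\end{enumerate}

Choose $j\geq1$ with $2^j>d$, and take $G_j,\kappa_1,\kappa_2$ from the consequence of Statement~\ref{st_growth}. Choose an integer $C\geq\max(2,u_0,X_0)$ such that, for all $X\geq C$,
\[
(\log X)^d\leq\kappa_1(\log X)^{2^j},\qquad\kappa_2(\log X)^{2^j}<X.
\]
Put $X=x+C$. Form the conjunction of $G_j$, of $\Sigma(x,X)$, and of the inequalities $y\leq U$ for all unknowns $y$ of $\Sigma$. Let $P(x,\tilde y)=0$ be the equation obtained by summing squares.

In every solution of this equation, all unknowns are at most
\[
2^{\kappa_2(\log(x+C))^{2^j}}<2^X.
\]
This proves item 2 of the theorem. By (a), it also shows that solvability implies $x\in A$.

If $x\in A$, take a solution of $G_j$ with $U\geq2^{(\log X)^d}$, together with the solution of $\Sigma$ from (b). These give a solution of $P(x,\tilde y)=0$. This proves item 1, and with it the equality $\mathrm D=\NP$. \qed

\begin{thebibliography}{99}

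\bibitem{am} L.~Adleman, K.~Manders. Diophantine complexity. \emph{Proc. 17th IEEE Symposium on Foundations of Computer Science} (1976), 81--88.

\bibitem{bis} D.~A.~M.~Barrington, N.~Immerman, H.~Straubing. On uniformity within $\mathrm{NC}^1$. \emph{J. Comput. System Sci.} 41 (1990), 274--306.

\bibitem{bt} R.~Beigel, J.~Tarui. On ACC. \emph{Comput. Complexity} 4 (1994), 350--366.

\bibitem{bmst} N.~H.~Bshouty, Y.~Mansour, B.~Schieber, P.~Tiwari. Fast exponentiation using the truncation operation. \emph{Comput. Complexity} 2 (1992), 244--255.

\bibitem{co} D.~Cantone, E.~G.~Omodeo. On the proof of the Diophantine singlefold-ness conjecture: Canonical height quotients and exact witness transfer. arXiv:2611.38234 (2026).

\bibitem{cdl} A.~Chiu, G.~Davida, B.~Litow. Division in logspace-uniform $\mathrm{NC}^1$. \emph{RAIRO Theor. Inform. Appl.} 35 (2001), 259--275.

\bibitem{cre} J.~E.~Cremona. \emph{Algorithms for Modular Elliptic Curves}, 2nd ed. Cambridge University Press, 1997.

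\bibitem{der} M.-M.~Derriennic. Sur l'approximation de fonctions int\'egrables sur $[0,1]$ par des polyn\^omes de Bernstein modifi\'es. \emph{J. Approx. Theory} 31 (1981), 325--343.

\bibitem{dp} B.~Dumitru, M.~Prunescu. Straight-line programs for the solutions of Pell's equation. arXiv:2609.28649 (2026).

\bibitem{grz} A.~Grzegorczyk. Some classes of recursive functions. \emph{Rozprawy Matematyczne} 4 (1953).

\bibitem{hab} W.~Hesse, E.~Allender, D.~A.~M.~Barrington. Uniform constant-depth threshold circuits for division and iterated multiplication. \emph{J. Comput. System Sci.} 65 (2002), 695--716.

\bibitem{hoe} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.

\bibitem{jm} J.~P.~Jones, Yu.~V.~Matijasevi\v c. Register machine proof of the theorem on exponential Diophantine representation of enumerable sets. \emph{J. Symbolic Logic} 49 (1984), 818--829.

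\bibitem{lz} K.~L\"urwer-Br\"uggemeier, M.~Ziegler. On faster integer calculations using non-arithmetic primitives. arXiv:0709.0624 (2007).

\bibitem{mar} S.~S.~Marchenkov. Superpositions of elementary arithmetic functions. \emph{J. Appl. Ind. Math.} 1 (2007), 351--360.

\bibitem{mat} Yu.~V.~Matiyasevich. \emph{Hilbert's Tenth Problem}. MIT Press, 1993.

\bibitem{maz02} S.~Mazzanti. Plain bases for classes of primitive recursive functions. \emph{Math. Log. Quart.} 48 (2002), 93--104.

\bibitem{maz12} S.~Mazzanti. CRN elimination and substitution bases for complexity classes. \emph{Fund. Inform.} 120 (2012), 29--58.

\bibitem{maz15} S.~Mazzanti. Bases for $\mathrm{AC}^0$ and other complexity classes. \emph{Fund. Inform.} 136 (2015), 433--460.

\bibitem{maz20} S.~Mazzanti. New substitution bases for complexity classes. \emph{Math. Log. Quart.} 66 (2020), 37--50.

\bibitem{oai} OpenAI. Single-fold Diophantine representations. Preprint, September 2026, \texttt{github.com/openai/math}.

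\bibitem{pol} C.~Pollett. On the bounded version of Hilbert's tenth problem. \emph{Arch. Math. Logic} 42 (2003), 469--488.

\bibitem{pss} M.~Prunescu, L.~Sauras-Altuzarra, J.~M.~Shunia. A minimal substitution basis for the Kalm\'ar elementary functions. arXiv:2505.23787 (2025, revised 2026).

\bibitem{rod} D.~R\"odding. \"Uber die Eliminierbarkeit von Definitionsschemata in der Theorie der rekursiven Funktionen. \emph{Z. Math. Logik Grundlagen Math.} 10 (1964), 315--330.

\bibitem{sp} J.~M.~Shunia, M.~Prunescu. Short recurrences and straight-line programs for primes. arXiv:2610.13365 (2026).

\bibitem{sil} J.~H.~Silverman. \emph{The Arithmetic of Elliptic Curves}, 2nd ed. Springer, 2009.

\bibitem{vol} S.~A.~Volkov. \emph{Finite Bases with Respect to the Superposition in Classes of Elementary Recursive Functions}. Dissertation, Moscow State University, 2009. arXiv:1611.04843.

\end{thebibliography}

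\end{document}
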